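# Every countable group embeds in a simple product of two polycyclic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ and $B$ be countable groups, neither of which is covered by the solution sets of finitely many reduced one-variable equations of length at most three. We prove that every countable group embeds in a simple group $G=AB$ with $A\cap B=1$. Both factors may be the polycyclic group $\mathbb Z^2\rtimes\mathbb Z$, or a metabelian group of exponent $4$, or a group whose proper subgroups are all finite cyclic. This answers negatively Amberg's problem of whether a product of two groups with the maximal (or minimal) condition on subgroups satisfies the same condition.

## 1. Introduction

A factorization $G=AB$ of a group into two subgroups is *exact* if $A\cap B=1$. Following Giudici, Li and Xia [5], it is *homogeneous* if $A\cong B$. A central question in the theory of products of groups [2] is which finiteness conditions pass from the factors to the product.

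**Problem 1** (Amberg; [8, Problem 7.56]). If $A$ and $B$ satisfy the maximal (respectively, minimal) condition on subgroups, does $G=AB$ satisfy it?

**Problem 2** (Amberg; [8, Problem 13.27]). If $G=AB=AC=BC$ with $A,B,C$ polycyclic-by-finite, is $G$ polycyclic-by-finite?

The same question arises for finite Prüfer rank and for finite exponent.

### Previous results

In Problem 1, the group $G$ is known to satisfy the corresponding chain condition on *normal* subgroups [1, 2]. The stronger positive results need solubility or a similar hypothesis.

- A product of two abelian groups is metabelian (Itô [7]). It has finite exponent if the factors do (Howlett [6]; see also [2]).
- A soluble product of two polycyclic groups is polycyclic (Lennox and Roseblade [9], Zaitsev [16]).
- A soluble product of two groups of finite Prüfer rank has finite Prüfer rank (Sysak and Wilson; see [2, Chapter 4]).

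In the negative direction, Suchkov [15] found a non-periodic product of two locally finite groups of unbounded exponent. Recently Li, Nasybullov and Gong [10] found an insoluble product of an abelian group and a group of nilpotency class two. The factors in these examples satisfy neither chain condition. To my knowledge, Problems 1 and 2 and their analogues for rank and exponent have remained open.

### New results

Let $F$ be a subset of a group $A$. A *short word over $F$* is an expression
$$w(t)=t^{e_1}f_1\cdots t^{e_k}f_k,\qquad 1\le k\le 3,\quad e_j=\pm1,\quad f_j\in F,$$
that is cyclically reduced: $f_j\neq1$ whenever $e_{j+1}=-e_j$, with indices taken modulo $k$.

Call $a\in A$ *generic for $F$* if $w(a)\ne1$ for every short word $w$ over $F$. Call $A$ **flexible** if every finite subset of $A$ has a generic element.

**Theorem A.** *Let $(A_i)_{i\in I}$ be a finite or countable family of countable flexible groups, and let $H$ be any countable group. There is a countable simple group $G$ containing copies of $H$ and of all the $A_i$ such that*
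$$G=A_iA_j\quad\text{and}\quad A_i\cap A_j=1\qquad\text{for all }i\ne j.$$

**Corollary B.** *Let $A$ be one of the following groups:*

1. *the polycyclic metabelian group $P=\mathbb Z^2\rtimes\mathbb Z$, where a generator of $\mathbb Z$ acts by $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$;*
2. *the infinite simple group $T$ described in Section 2, whose proper subgroups are finite cyclic and which satisfies both chain conditions;*
3. *the restricted wreath product $W_r=C_r\wr\bigoplus_{\mathbb N}C_r$ for a prime $r$, which is metabelian of exponent $r^2$.*

*Then every countable group $H$ embeds in a simple group with exact factorizations $G=AB=AC=BC$, where $B\cong C\cong A$.*

Take $H$ free of countably infinite rank. Then $G$ satisfies neither chain condition, has infinite Prüfer rank, and is not periodic. Therefore **both parts of Problem 1, Problem 2, and the rank and exponent questions have negative answers.**

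### The method

A factorization is a transitivity statement (compare [5, Lemmas 2.2 and 2.11]). We have $G=AB$ exactly when $G$ has one orbit on $G/A\times G/B$. In [5] this is the set of $2$-arcs through a vertex of a digraph.

That paper passes from transitivity to a homogeneous factorization, and then shows that finite homogeneous factorizations are rigid. The factors determine the prime divisors of the order of the product, and only four families of nonabelian finite simple groups can have a proper one [5, Lemma 3.2 and Proposition 3.3].

Here we start from a free product, which has infinitely many orbits on pairs of cosets, and merge these orbits one at a time. Corollary B shows that the rigidity disappears for infinite groups.

Each merger imposes one relation $g=ab$ with $a$ and $b$ generic. The work lies in showing that the factors survive, and the tools for this come from small cancellation theory. The direct limit follows the pattern of Olshanskii [12] and Osin [14]. Our condition (C2) is modelled on Osin's linear bound for isolated components [13]. The curvature count is of the classical $C(4)$–$T(4)$ type [11], applied to objects similar to the pictures of Bogley and Pride [3]. None of these results is used in the proof.

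Besides elementary topology, we use only van der Waerden's theorem and the two existence theorems quoted in Section 2.

## 2. Flexible groups

A subgroup $U\le A$ is *malnormal* if $U\cap gUg^{-1}=1$ for all $g\notin U$.

**Lemma 2.1.** *Suppose that for each finite $F\subseteq A$ and each integer $N$ there is a malnormal cyclic subgroup $U\le A$ with $U\cap F\subseteq\{1\}$ whose order is infinite or a prime greater than $N$. Then $A$ is flexible.*

*In particular, a group with a malnormal infinite cyclic subgroup of infinite index is flexible.*

*Proof.* Fix $F$. There are finitely many short words over $F$. By van der Waerden's theorem there is $N\ge3$ such that every colouring of $\{1,\dots,N\}$ by these words has a monochromatic three-term progression. Take $U=\langle u\rangle$ for this $F$ and $N$.

Suppose that no power of $u$ is generic for $F$. Colour $j$ by a short word that vanishes at $u^j$. We obtain a short word $w$ and elements $a,x\in U$, with $x\neq1$, such that
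$$w(ax^{-1})=w(a)=w(ax)=1.$$

Put $g_j=a^{e_1}f_1\cdots a^{e_{j-1}}f_{j-1}$, so that $g_1=g_{k+1}=1$, and put $x_j=g_jx^{e_j}g_j^{-1}$. Since $a$ and $x$ commute, the equations give
$$x_1\cdots x_k=1=x_1^{-1}\cdots x_k^{-1}.$$
Hence the $x_j$ commute. This is clear for $k\le2$, and for $k=3$ we have $x_1x_2=x_3^{-1}=x_2x_1$.

By malnormality the centralizer of $x_1$ is $U$. Thus $1\ne x_j\in U\cap g_jUg_j^{-1}$, and so $g_j\in U$ for all $j$. Consequently each $f_j$ lies in $U\cap F$ and equals $1$. As $w$ is cyclically reduced, $w=t^{\pm k}$. Then $x^k=1$, a contradiction.

For the last assertion, the given subgroup has infinitely many conjugates, and they intersect pairwise trivially. One of them therefore avoids $F\setminus\{1\}$. ∎

We use two known existence theorems.

- **Olshanskii** [12, Theorem 28.3]. There is an infinite simple torsion-free group $T_0$ whose proper subgroups are all cyclic.
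- **Obraztsov** (see [12, Theorem 35.1]). Let $(G_\mu)$ be a countable family of at least two nontrivial countable groups without involutions, and let $n$ be a sufficiently large odd integer. There is a countable simple group containing all the $G_\mu$ in which every proper subgroup is cyclic of order dividing $n$ or is conjugate into some $G_\mu$.

The group $T_0$ is generated by any two non-commuting elements, so it is countable.

Let $T$ be the group given by Obraztsov's theorem when the $G_\mu$ are the cyclic groups of all odd prime orders. It is infinite, simple and periodic. Every proper subgroup is cyclic, of prime order or of order dividing $n$. Hence $T$ satisfies both chain conditions.

**Lemma 2.2.** *The groups $P$, $T_0$, $T$ and $W_r$ are flexible.*

*Proof.* *The group $P$.* No nontrivial power of the defining matrix has eigenvalue $1$. So the complement $\mathbb Z$ is malnormal, and Lemma 2.1 applies.

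*The group $T_0$.* Let $U$ be the centralizer of an element $x\ne1$. It is proper, hence infinite cyclic. Every proper subgroup containing $x$ is cyclic, and so lies in $U$. Therefore $U$ is self-normalizing and is the centralizer of each of its nontrivial elements. It follows that $U$ is malnormal. Its index is infinite because $T_0$ is infinite and simple. Apply Lemma 2.1.

*The group $T$.* A subgroup whose order is a prime not dividing $n$ is maximal and not normal. It is therefore self-normalizing, and hence malnormal. If the prime is large enough, this subgroup contains no nontrivial element of a given finite set. Apply Lemma 2.1.

*The group $W_r$.* Write $W_r=\mathbb F_r[E]\rtimes E$, where $E$ is an infinite elementary abelian $r$-group and $(m,g)(m',g')=(m+gm',gg')$. A given finite set $F$ lies in $V=\mathbb F_r[E_0]\rtimes E_0$ for some finite $E_0\le E$. Choose $d,z\in E$ independent modulo $E_0$, and put $a=(z,d)$.

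Suppose that $w(a)=1$ for a short word $w$ over $F$. Projecting to $E/E_0$ gives $\sum e_j\equiv0\pmod r$. Since $k\le3$, there are two cases.

- All $e_j$ are equal and $k=r$. The part of the first coordinate of $w(a)$ supported on $z\langle E_0,d\rangle$ is then $\pm(h_1+\dots+h_r)z$, where the $h_j$ lie in distinct cosets of $E_0$. This is nonzero, a contradiction.
- We have $k=2$ and $e_2=-e_1$. Then $afa^{-1}\in V$ for some $1\ne f=(m,g)\in V$. But
$$afa^{-1}=\bigl((1-g)z+dm,\ g\bigr),$$
and the cosets $zE_0$, $dE_0$ and $E_0$ are distinct. So $g=1$ and $m=0$, a contradiction. ∎

## 3. Diagrams and the inductive conditions

Let $(A_i)_{i\in J}$ be a countable family of at least two countable groups. Let $Y_i$ be a presentation complex for $A_i$, with single vertex $y_i$, and put $Y=\bigsqcup_i Y_i$.

Form $X_0$ from $Y$ by adding a vertex $o$ and an edge from $o$ to each $y_i$. Then $\pi_1(X_0)$ is the free product of the $A_i$.

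Throughout, $X$ denotes a complex obtained from $X_0$ by attaching $2$-cells. Let $\Pi(X)$ be the set of homotopy classes, relative to endpoints, of paths in $X$ with endpoints among the $y_i$. The natural map $\Pi(X_0)\to\Pi(X)$ is onto.

### Diagrams

A **diagram** over $X$ consists of

- a compact connected oriented planar surface $\Sigma$ with nonempty boundary,
- a map $f\colon\Sigma\to X$, and
- a finite, possibly empty, family of disjoint closed arcs in $\partial\Sigma$, called **sides**.

We require that the endpoints of the sides map to points $y_i$, and that the rest of $\partial\Sigma$ maps into $Y$.

The closed boundary arcs between consecutive sides are called **corners**. Boundary components containing no side are called **circles**. Using the boundary orientation, each side has a label in $\Pi(X)$, and each corner has a label in some $A_i=\pi_1(Y_i)$. We write

- $n(\Sigma)$ for the number of sides, which equals the number of corners;
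- $\beta(\Sigma)$ for the number of boundary components, so that $\chi(\Sigma)=2-\beta(\Sigma)$;
- $\ell_F(\Sigma)$ for the number of corners with label outside a set $F\subseteq\bigsqcup_iA_i$;
- $\omega(\Sigma)$ for the sum, over all sides, of the values of a function $\omega\colon\Pi(X)\to[0,\infty)$ on their labels.

A **shortcut** is a properly embedded arc $\gamma\subset\Sigma$, with both ends in the interiors of corners (possibly the same corner), such that

1. $f\circ\gamma$ is homotopic in $X$, relative to its endpoints, to a path in $Y$; and
2. $\gamma$ does not cut off a disc that contains no side.

A diagram is **taut** if it has no shortcut. Tautness is unchanged by homotopies of $f$ that fix the corners and circles.

### The two conditions

**(C1)** If $i\ne j$, every loop in $Y_i$ that is freely homotopic in $X$ to a loop in $Y_j$ is null-homotopic in $Y_i$.

**(C2)** For every finite $S\subseteq\Pi(X)$ and every $\varepsilon>0$, there are a finite set $F\subseteq\bigsqcup_i A_i$ and a function $\omega\colon\Pi(X)\to[0,\infty)$, with $\omega\le\varepsilon$ on $S$, such that every taut diagram over $X$ satisfies
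$$\ell_F(\Sigma)\le\varepsilon\,\beta(\Sigma)+\omega(\Sigma).$$

Taking the second loop in (C1) to be constant shows that each $A_i$ embeds in $\pi_1(X)$. Condition (C1) also says that $A_i$ meets every conjugate of $A_j$ trivially.

In (C2) the set $F$ may be enlarged, and we always take it closed under inversion.

**Lemma 3.1.** *Let $X$ satisfy (C1), and let $c$ be a corner of a taut diagram $\Sigma$ over $X$. Let $Q\subseteq\Sigma$ be a compact connected subsurface containing $c$. Suppose that $f|_Q$ is homotopic to a map $\tilde f\colon Q\to Y_i$, by a homotopy fixing the corners contained in $Q$.*

*Then $Q$ contains no other corner, and $\tilde f$ maps the component of $\partial Q$ containing $c$ to a null-homotopic loop in $Y_i$.*

*Proof.* Every boundary arc of $\Sigma$ joining two distinct corners contains a side. So a properly embedded arc in $Q$ from $c$ to another corner would be a shortcut.

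Write the component of $\partial Q$ containing $c$ as $c\cup\alpha$. Push $\alpha$ slightly into the interior of $Q$, sliding its ends into the interior of $c$. The resulting arc $\gamma$ satisfies condition 1 for a shortcut. Since $\Sigma$ is taut, $\gamma$ cuts off a disc containing no side.

The boundary of that disc consists of $\gamma$ and a subarc of $c$. Hence $\tilde f(c\cup\alpha)$ is null-homotopic in $X$. By (C1) it is null-homotopic in $Y_i$. ∎

**Lemma 3.2.** *$X_0$ satisfies (C1) and (C2).*

*Proof.* For (C1), retract $X_0$ onto $Y_i$ by collapsing everything else to $y_i$.

For (C2), let $Y_i^+$ be $Y_i$ together with the adjacent half of the edge $oy_i$. Represent each $s\in\Pi(X_0)$ by a fixed concatenation of loops in $Y$ and edge paths $y_i\,o\,y_j$. The midpoints of the edges $oy_i$ cut this path into finitely many *segments*, say $\lambda(s)$ of them. A segment lying in $Y_i^+$ gives an element of $A_i$ under the retraction $Y_i^+\to Y_i$. Call this element a *syllable* of $s$.

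Given $S$ and $\varepsilon$, choose an integer $N\ge1$ with $\lambda(s)/N\le\varepsilon$ for all $s\in S$. Let $F$ consist of all nonempty products, within one $A_i$, of at most $N$ syllables of members of $S$, together with their inverses. Put
$$\omega(s)=\lambda(s)/N\quad(s\in S),\qquad \omega(s)=\lambda(s)\quad(s\notin S).$$

Let $\Sigma$ be taut. After a homotopy fixing the corners and circles, each side traces the chosen representative of its label, and $f$ is transverse to the midpoints. Cut $\Sigma$ along the preimage of the midpoints. The piece $Q_c$ containing a corner $c$ maps into some $Y_i^+$.

By Lemma 3.1, distinct corners lie in distinct pieces, and the inverse of the label of $c$ is the product of the syllables read along the rest of its boundary component in $Q_c$. In particular, distinct corners use disjoint sets of segments.

Give a segment weight $1/N$ if its side has label in $S$, and weight $1$ otherwise. A corner with label outside $F$ uses segments of total weight at least $1$. Therefore $\ell_F(\Sigma)\le\omega(\Sigma)$. ∎

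## 4. Merging two orbits

The orbits of $\pi_1(X)$ on pairs consisting of a coset of $A_i$ and a coset of $A_j$ correspond to the double cosets $A_i\,p\,A_j$ of path classes from $y_i$ to $y_j$. The next proposition merges two of them.

**Proposition 4.1.** *Let $X$ satisfy (C1) and (C2). Suppose that $i\ne j$ and that $A=A_i$ and $B=A_j$ are flexible. Let $p,q\in\Pi(X)$ run from $y_i$ to $y_j$, with $q\notin ApB$.*

*Then there are $a\in A$ and $b\in B$ such that the complex $X'$, obtained from $X$ by attaching a $2$-cell along $apbq^{-1}$, satisfies (C1) and (C2).*

The proof occupies this section. Apply (C2) to
$$S_0=\{p^{\pm1},q^{\pm1}\},\qquad\varepsilon=1/9,$$
and call the resulting set and function $F_0$ and $\omega_0$. Choose $a$ generic for $F_0\cap A$ and $b$ generic for $F_0\cap B$.

Regard the new cell as a rectangle $D$ with edges $a,p,b,q^{-1}$, where the edges $a$ and $b$ map into $Y$.

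### Step 1. Decomposing a diagram

Let $(\Sigma,f)$ be a diagram over $X'$ with $f(\partial\Sigma)\subseteq X$. Its sides thus have labels in $\Pi(X)$. Put $n=n(\Sigma)$.

Call two maps $\Sigma\to X'$ *equivalent* if they agree on $\partial\Sigma$ and send each path with endpoints on $\partial\Sigma$ to the same homotopy class in $X'$. Equivalence preserves labels and tautness. A homotopy relative to $\partial\Sigma$ gives an equivalent map. So does any redefinition inside a disc in the interior of $\Sigma$, since paths can be moved off that disc.

By transversality, we may replace $f$ by an equivalent map of the following form. There are $m$ disjoint rectangles in the interior of $\Sigma$, called **bands**. Each is identified homeomorphically with $D$ and then mapped by the characteristic map of the new cell. The rest of $\Sigma$ maps into $X$. **Choose such a map with $m$ least.**

Each band has a $p$-side, a $q$-side and two **ends**, which read $a^{\pm1}$ and $b^{\pm1}$. Removing the interiors of the bands leaves a diagram $\Sigma_0$ over $X$. Its sides are the $n$ original sides and the $2m$ band sides. Its corners are the original corners and the band ends.

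In Steps 1–3 we assume $n+m>0$.

If $\Sigma_0$ has a shortcut, homotope $f$ on $\Sigma_0$, within $X$ and relative to the boundary, so that the shortcut maps into $Y$. Then cut along it. Repeat this on the resulting pieces, choosing the endpoints of each new arc distinct from all earlier endpoints.

Each cut raises the total Euler characteristic by $1$, and no cut creates a disc without sides. The total Euler characteristic therefore never exceeds $n+2m$, and the process stops. The final pieces are taut diagrams over $X$, which we call **regions**. No region is a disc without sides.

A region is **outer** if it contains an original side, and **inner** otherwise. There are at most $n$ outer regions.

The corners and circles of $\Sigma_0$, together with the cutting arcs, form a finite graph in $\Sigma$. Call its components **clusters**. Each cluster maps into one component of $Y$.

For a cluster $v$, let $k_v$ be the number of band ends in $v$, and $n_v$ the number of original corners in $v$. Counting endpoints of sides shows that exactly $k_v+n_v$ corners of regions run along $v$.

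The surface $\Sigma$ is the disjoint union of the clusters, $n+2m$ open sides, $m$ open bands, and the interiors of the regions. Hence
$$\chi(\Sigma)=\sum_v\chi(v)+\sum_R\chi(R)-n-m.$$
Define
$$\kappa(v)=\chi(v)-\tfrac14k_v-\tfrac34n_v,\qquad \delta(R)=\tfrac14n(R)-\chi(R).$$
Since $\sum_v k_v=2m$, $\sum_v n_v=n$ and $\sum_R n(R)=n+2m$, we obtain
$$\chi(\Sigma)=\sum_v\kappa(v)-\sum_R\delta(R).\tag{1}$$

### Step 2. Local estimates

**Claim 1.** *No corner of a region has label $1$ and lies between two $p$-sides or between two $q$-sides of bands.*

Suppose that there is such a corner. Its two adjacent sides are distinct, because the endpoints of a band side map to different components of $Y$. They belong to different bands, because a band has one side of each kind.

The corner joins points of these two bands that correspond to the same vertex of $D$. The boundary of the region runs towards that vertex along one side and away from it along the other. So the two bands map to $D$ with opposite orientations.

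Join the two points by an arc through the interior of the region, parallel to the corner. A small neighbourhood of this arc and the two bands is a disc in the interior of $\Sigma$. Its boundary reads $\rho\cdot1\cdot\rho^{-1}\cdot1$ in $X$, where $\rho$ is the boundary loop of $D$. We can therefore redefine $f$ to map this disc into $X$. This removes two bands, contrary to the minimality of $m$.

**Claim 2.** *Every inner region has $\delta(R)\ge0$. If it has a side and $\delta(R)=0$, then it is a disc.*

Both assertions are immediate if $\chi(R)\le0$. So let $R$ be a disc. Its corners map alternately into $Y_i$ and $Y_j$, so $n(R)$ is positive and even.

Suppose that $n(R)=2$. Then $s'=xsy$, where $s,s'\in\{p,q\}$ and $x\in A$, $y\in B$ are the corner labels. Since $q\notin ApB$, we have $s=s'$. Now (C1) gives $x=1$, contradicting Claim 1. Thus $n(R)\ge4$, which proves the claim.

Now put
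$$d(R)=\begin{cases}\delta(R)&\text{if $R$ is inner,}\\ \delta(R)+2&\text{if $R$ is outer,}\end{cases}\qquad\quad \Delta=\sum_Rd(R).$$
All the numbers $d(R)$ are nonnegative.

**Claim 3.** *Let $F$ and $\omega$ be given by (C2) for $X$, applied to a finite set containing $S_0$ and a constant $\eta\le1/9$. Then*
$$\sum_R\ell_F(R)\le9\eta\,\Delta+\omega(\Sigma).\tag{2}$$

Put $\|R\|=n(R)+\beta(R)$. Since $\beta(R)\ge1$,
$$\|R\|=4\delta(R)+8-3\beta(R)\le4\delta(R)+5.$$
Let $\omega^\partial(R)$ be the total weight of the original sides in $R$. The region $R$ is taut and its band sides have labels in $S_0$, so
$$\ell_F(R)\le\eta\|R\|+\omega^\partial(R).$$

If $R$ is outer, then $\|R\|\le4d(R)$. If $R$ is inner and $\ell_F(R)\ge1$, then $\|R\|\ge1/\eta\ge9$. This forces $\delta(R)\ge1$, and hence $\|R\|\le9d(R)$.

In both cases $\ell_F(R)\le9\eta\,d(R)+\omega^\partial(R)$. This inequality is trivial when $\ell_F(R)=0$. Summing over the regions gives (2).

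Call a corner of a region **large** if its label lies outside $F_0$. Let $L_v$ be the number of large corners along the cluster $v$, and put $L=\sum_vL_v$. By (2),
$$L\le\Delta+\omega_0(\Sigma).\tag{3}$$

**Claim 4.** *If $n_v=0$, then $\kappa(v)\le\frac34L_v$.*

If $v$ is not a tree, then $\kappa(v)\le0$. Suppose that $v$ is a tree. It contains no original corner and no circle of $\Sigma$. So it lies in the interior of $\Sigma$ and contains a band end. Thus $\kappa(v)\le\frac34$, and we may assume that $L_v=0$.

Suppose that $v$ maps into $Y_i$; the case of $Y_j$ is the same. The closed walk around the tree $v$ passes alternately along band ends and corners of regions. It is null-homotopic in $v$. So it gives an equation in $A$ of the form
$$a^{e_1}f_1\cdots a^{e_k}f_k=1,\qquad k=k_v,\quad f_1,\dots,f_k\in F_0\cap A.$$

A cyclic subword $a^{e}\cdot1\cdot a^{-e}$ would come from a corner excluded by Claim 1. The word is therefore cyclically reduced. Since $a$ is generic, $k_v\ge4$, and so $\kappa(v)\le0$.

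### Step 3. The global estimate

If $n_v\ge1$, then $\kappa(v)\le\frac14-\frac14k_v$, and there are at most $n$ such clusters. Put
$$K=\sum_{v:\ n_v\ge1}k_v.$$
We also have $\sum_R\delta(R)\ge\Delta-2n$. So (1) and Claim 4 give
$$\chi(\Sigma)\le\tfrac34L+\tfrac14n-\tfrac14K-\Delta+2n.$$
Substituting (3) and rearranging yields
$$\Delta+K\le 9n+3\,\omega_0(\Sigma)-4\chi(\Sigma).\tag{4}$$

### Step 4. $X'$ satisfies (C1)

A free homotopy in $X'$ between loops in two different components of $Y$ is a diagram $\Sigma$ that is an annulus without sides. It suffices to show that $m=0$. The two loops are then freely homotopic in $X$, where (C1) holds.

Suppose that $m>0$. Here $n=0$ and $\chi(\Sigma)=0$, so (4) gives $\Delta=0$. Every region is inner and has $\delta(R)=0$. By (3) we have $L=0$. Claim 4 gives $\kappa(v)\le0$ for all $v$, and then (1) gives $\kappa(v)=0$ for all $v$.

Consequently, every cluster containing a band end has $\chi(v)=k_v/4>0$. It is thus a tree in the interior of $\Sigma$. By Claim 2, every region with a side is a disc.

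Let $Z$ be the union of the bands, these trees and these discs. Then $Z$ is nonempty and compact. It misses $\partial\Sigma$, because the boundary of each disc runs along band sides and these trees.

The set $Z$ is also open in $\Sigma$. Each band side has a band on one side and one of the discs on the other. The walk around each tree shows that the tree is completely surrounded by bands and discs.

This contradicts the connectedness of $\Sigma$. Hence $m=0$.

### Step 5. $X'$ satisfies (C2)

Choose a section $\sigma$ of the surjection $\Pi(X)\to\Pi(X')$. Let a finite set $S'\subseteq\Pi(X')$ and $\varepsilon>0$ be given. Put $S=S_0\cup\sigma(S')$, and choose an integer $N\ge1$ with
$$\frac{10+3\omega_0(s)}{N}\le\varepsilon\qquad\text{for all }s\in S.$$

Apply (C2) for $X$ to $S$ and $\eta=1/(9N)$, obtaining $F_1$ and $\omega_1$. Let $F'$ be the finite set of nonempty products, within one factor, of at most $2N+1$ elements of $F_1\cup\{a^{\pm1},b^{\pm1}\}$. For $s\in\Pi(X')$ define
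$$\omega'(s)=\frac{9+3\,\omega_0(\sigma s)}{N}+\omega_1(\sigma s).$$
Then $\omega'\le\varepsilon$ on $S'$.

Let $\Sigma$ be a taut diagram over $X'$. We may assume that $n=n(\Sigma)>0$. After a homotopy fixing the corners and circles, each side with label $s$ maps into $X$ and represents $\sigma s$. Decompose $\Sigma$ as in Step 1.

Let $c$ be an original corner, lying in the cluster $v$. A regular neighbourhood $Q$ of $v$ deformation retracts onto $v$, and $v$ maps into one component of $Y$. By Step 4, Lemma 3.1 applies to $X'$ and $Q$.

The lemma shows first that $n_v=1$. It also expresses the label of $c$ as a product of labels of band ends and of region corners along $v$, or their inverses. Each of these $2k_v+1$ ends and corners is used at most once.

Thus the label of $c$ lies in $F'$ unless $k_v>N$ or some region corner along $v$ has label outside $F_1$. Distinct original corners lie in distinct clusters. Using (2), (4) and $-\chi(\Sigma)\le\beta(\Sigma)$, we obtain
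$$\begin{aligned}
\ell_{F'}(\Sigma)&\le \frac KN+\sum_R\ell_{F_1}(R)\\
&\le \frac{K+\Delta}{N}+\omega_1(\Sigma)\\
&\le\frac{9n+3\,\omega_0(\Sigma)+4\beta(\Sigma)}{N}+\omega_1(\Sigma)\\
&\le\varepsilon\,\beta(\Sigma)+\omega'(\Sigma).
\end{aligned}$$
This is (C2) for $X'$, and Proposition 4.1 is proved. ∎

## 5. Proofs of the main results

**Proof of Theorem A.** Enlarge the family $(A_i)_{i\in I}$ by adding one new copy of each of $T$, $T_0$ and $P$. By Lemma 2.2, all its members are still flexible. Put $J=I\sqcup\{0\}$ and $A_0=H$, and form $X_0$ as in Section 3. By Lemma 3.2 it satisfies (C1) and (C2). No hypothesis on $H$ is needed there.

*Construction.* The set $\Pi(X_0)$ is countable. Enumerate all pairs $(p_t,q_t)$, $t\ge1$, of classes in $\Pi(X_0)$ that both run from some $y_i$ to some $y_j$, with $i,j\in I$ distinct.

Suppose that $X_{t-1}$ has been constructed and satisfies (C1) and (C2). If $q_t\in A_i\,p_tA_j$ in $\Pi(X_{t-1})$, put $X_t=X_{t-1}$. Otherwise obtain $X_t$ from Proposition 4.1. In both cases $X_t$ satisfies (C1) and (C2), and $q_t\in A_i\,p_tA_j$ in $\Pi(X_t)$.

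Put $X_\infty=\bigcup_tX_t$ and $G=\pi_1(X_\infty,o)$. The group $G$ is countable. A map from an annulus to $X_\infty$ has image in some $X_t$, so $X_\infty$ satisfies (C1). Therefore the edges $oy_i$ identify $H$ and the $A_i$ with subgroups of $G$ that intersect pairwise trivially.

*Factorization.* Let $i,j\in I$ be distinct and let $g\in G$. Write $\tau_i$ for the edge from $o$ to $y_i$, and represent $g$ by a loop in $X_0$. The pair
$$(\tau_i^{-1}\tau_j,\ \tau_i^{-1}g\,\tau_j)$$
occurs in the enumeration. So its two members lie in the same double coset in $\Pi(X_\infty)$, which says that $g\in A_iA_j$. Thus $G=A_iA_j$.

*Simplicity.* We have exact factorizations $G=TT_0=TP=T_0P$. Let $M$ be a proper normal subgroup of $G$.

Suppose that $T\le M$. Then $M=T(M\cap T_0)$, and the simplicity of $T_0$ gives $M=T$. Both $T_0$ and $P$ are then isomorphic to $G/M$. This is impossible, since $P$ is not simple. The same argument excludes $T_0\le M$. Hence $M\cap T=M\cap T_0=1$.

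Now let $xy\in M$, with $x\in T$ and $y\in T_0$. Choose $e\ge1$ with $x^e=1$. Then $y^e\in M\cap T_0=1$. As $T_0$ is torsion-free, $y=1$, and then $x\in M\cap T=1$. Thus $M=1$. ∎

**Proof of Corollary B.** By Lemma 2.2, Theorem A applies to three copies of $A$. ∎

**Corollary C.** *For any two countable flexible groups $A$ and $B$, there are $2^{\aleph_0}$ pairwise non-isomorphic simple groups that are exact products of $A$ and $B$.*

*Proof.* There are $2^{\aleph_0}$ isomorphism types of finitely generated groups (B. H. Neumann; see [4, Chapter III]). By Theorem A, each embeds in such a product. A countable group has only countably many finitely generated subgroups. ∎

**Scope.** By Itô's theorem, the metabelian factors in Corollary B cannot both be replaced by abelian ones. A flexible group has no nontrivial finite conjugacy class, as the words $tft^{-1}f'$ show. So Theorem A says nothing about products of nilpotent, abelian-by-finite or Chernikov groups. It also does not decide whether the exponent of a *finite* product is bounded in terms of the exponents of its factors.
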